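\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}

\begin{document}
\title{Distinguishing families of curves over finite fields by their fibres of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how many fibres are needed to tell apart two one-parameter families of curves over $\F_q$. For families given by equations of degree at most $h$ in the parameter, the Riemann hypothesis shows that the zeta functions of the fibres at places of norm $O(h^2)$ determine the Jacobian up to isogeny. We show that, when the monodromy is large and the $p$-rank is positive, the places of norm at most $h^{1+o(1)}$ already determine it up to geometric isogeny. The exponent $1$ is optimal. The result applies to ordinary cyclic trigonal curves and to abelian varieties with full symplectic monodromy. In particular, a non-isotrivial semistable elliptic curve over $\F_q(t)$ with conductor of degree $n$ is determined up to isogeny, among such curves, by its traces of Frobenius at the places of norm at most $n^{1+o(1)}$.
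\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $q$ be a power of a prime $p$ and let $K=\F_q(t)$. An abelian variety $A/K$ of dimension $g$ has, at each place $v$ of good reduction, a Frobenius polynomial and a trace
\[
P_v(A,T)=\prod_{j=1}^{2g}(1-\alpha_jT),\qquad a_v(A)=\sum_{j=1}^{2g}\alpha_j,\qquad |\alpha_j|=q^{\deg v/2}.
\]
If $A$ is the Jacobian of a family of curves, then $P_v$ is the numerator of the zeta function of the fibre at $v$.

Bucur, David, Feigon and Lal\'in \cite{BDFL}, following Kurlberg and Rudnick \cite{KR}, showed that the fibres of a random cyclic cover of the line over the rational points behave independently. Their starting point is that a polynomial of large degree takes independent values. The same principle applies to families of curves. If the coefficients of $y^3=F(x)$ are random polynomials in $t$ of degree less than $h$, then the fibres at the finite places of degree at most $\log_qh-1$ are independent. By contrast, the Riemann hypothesis implies that the polynomials $P_v$ with $\deg v\le 2\log_qh+O(1)$ determine all the others. We show that, apart from twists, the passage from freedom to rigidity takes place at the lower end of this range.

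The statement is simplest for elliptic curves.

\begin{theorem}\label{ell}
There is a constant $C=C(q)$ with the following property. Let $E_1,E_2$ be non-isotrivial elliptic curves over $K$ with conductors of degree at most $n$. Suppose that $a_v(E_1)=\pm a_v(E_2)$ at every place of good reduction for both with
\[
\deg v\le \log_qn+C\sqrt{\log n}\,\log\log n .
\]
Then $E_2$ is isogenous over $K$ to a quadratic twist of $E_1$. If all the signs are $+$, and if both curves are semistable or $p=2$, then $E_1$ and $E_2$ are isogenous over $K$.
\end{theorem}

Over $\Q$, Serre showed under the generalized Riemann hypothesis that two non-isogenous elliptic curves of conductor at most $N$ have different traces at a prime of size $O((\log N)^2)$; see \cite[Th\'eor\`eme 21]{Se} and the refinement in \cite[Section 4]{BK}. The same exponent $2$ appears for abelian varieties \cite{BFK}, and Mayle and Wang \cite{MW} treat geometric isogeny under the same hypothesis. Over function fields, bounds of this kind are unconditional, and a general one is due to Deligne \cite{EK}. Bucur and Kedlaya \cite[Introduction]{BK} suggest that the truth is closer to $O(\log N)$, and that $L$-function methods are unlikely to reach it. Since $n$ plays the role of $\log N$, Theorem \ref{ell} confirms this expectation for $\F_q(t)$, with the bound $(\log N)^{1+o(1)}$.

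In higher genus we measure a family by the degree of its coefficients. For abelian varieties $A_1,A_2$ over $K$, let $\cN_m$ be the set of $a\in\F_{q^m}$ at which both have good reduction and the two fibres are not isogenous over $\overline\F_q$. At such a point the polynomials $P_v$ differ. The \emph{monodromy group} of $A$ is the Zariski closure of the image of Galois on $V(A)=T_\ell(A)\otimes\overline\Q_\ell$, for a fixed prime $\ell\ne p$. For the Jacobian of a cyclic trigonal curve, with $q\equiv1\pmod 3$, the automorphism of order $3$ splits $V(A)$ into two eigenspaces $W$ and $W'$ of dimension $g$.

\begin{theorem}\label{trig}
Fix $q\equiv1\pmod3$ and $g\ge3$. For $i=1,2$ let $A_i$ be the Jacobian of a curve $y^3=F_{i,1}(x)F_{i,2}(x)^2$ of genus $g$ over $K$, where $F_{i,1}F_{i,2}$ is separable and the coefficients of the $F_{i,j}$ have degree at most $h$, with $h\ge3$. Suppose that $A_1$ is ordinary and that its monodromy group on $W$ contains $\SL_g$. If $A_1$ and $A_2$ are not isogenous over $\overline K$, then:
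\begin{enumerate}
\item[(i)] $\cN_m\ne\emptyset$ for some $m\le\log_qh+O(\sqrt{\log h}\,\log\log h)$;
\item[(ii)] for every $\varepsilon>0$ and $h\ge h_0(\varepsilon)$, there is an $m$ with $\log_qh\le m\le(1+\varepsilon)\log_qh$ and $|\cN_m|\gg_\varepsilon q^m$.
\end{enumerate}
\end{theorem}

The monodromy assumed here is that of the universal family \cite{AP}. The equations of the curves play almost no part in the proof, which gives the following as well.

\begin{theorem}\label{symp}
Fix any $q$, a locally closed subvariety $S$ of an affine space over $\F_q$, and an abelian scheme of relative dimension $g$ over $S$. Let $A_1,A_2$ be its fibres at two points of $S(K)$ whose coordinates have degree at most $h$, with $h\ge3$. Suppose that $A_1$ has positive $p$-rank and that its monodromy group contains $\Sp_{2g}$. If $A_1$ and $A_2$ are not isogenous over $\overline K$, then (i) and (ii) hold.
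\end{theorem}

The leading terms $\log_qn$ and $\log_qh$ cannot be lowered (Proposition \ref{sharp}). Nor can $m$ be prescribed in advance: a single set $\cN_m$ can be empty with $m=2\log_qh-O(1)$ (Proposition \ref{single}). The proof must therefore relate different finite fields to one another.

It does so in two steps. The first is an inequality between the numbers of zeros of $\Tr f(a)$ over different fields $\F_{q^m}$, for a rational function $f$. It carries information from the range of Weil's bound down to $q^m=(\deg f)^{1+o(1)}$. The second step attaches such an $f$ to the pair $A_1,A_2$. We compare the products of their $p$-adic unit roots and take the first $p$-adic digit at which they differ. If this is the $k$-th digit, the usual ramification bounds for unit roots (see \cite{KM}) allow $\deg f$ to be exponential in $k$, which would lose everything. We prove a bound polynomial in $k$.

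The idea of looking at the first digit of disagreement comes from the $\ell$-adic method of Faltings and Serre \cite{Fa,BK}, which we also use to bound $k$. The lowering of degrees by Cartier operators in Lemma \ref{lattice} goes back to Christol \cite{Ch} and Anderson \cite{An}. That lemma was suggested by an argument of de Jong \cite{dJ} which underlies Tsuzuki's minimal slope theorem \cite{Ts}.

The results have some limits. The base is the projective line. For $g\ge2$ we use the whole polynomial $P_v$ and not only the trace. In odd characteristic we do not separate an elliptic curve from its highly ramified quadratic twists. Nothing is claimed for number fields.

Section \ref{setting} fixes the notation and lists the results that we quote. In Section \ref{geometry} we deduce Theorems \ref{trig} and \ref{symp} from the two steps above, which are proved in Sections \ref{traces} and \ref{unit}. Section \ref{elliptic} treats elliptic curves and Section \ref{examples} gives the examples. Section \ref{heuristic} describes a model that explains the first step.

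\section{Setting and notation}\label{setting}

The \emph{degree} of a scalar, vector or matrix over $K$ is the least $D$ such that its entries can be written over a common denominator, with numerators and denominator of degree at most $D$. We write $\sigma$ for the substitution $t\mapsto t^q$. Thus
\begin{equation}\label{degrules}
\deg y^\sigma=q\deg y,\qquad \deg(\Theta y)\le\deg\Theta+\deg y .
\end{equation}
A bounded number of field operations multiplies degrees by at most a bounded factor.

For $f\in K$ and $a\in\F_{q^m}$ put $T_m(a)=\Tr_{\F_{q^m}/\F_q}f(a)$, with the convention that $f(a)=0$ at a pole, and let
\[
\delta_m=\delta_m(f)=q^{-m}\,|\{a\in\F_{q^m}:T_m(a)\ne0\}| .
\]
We call $f$ \emph{trivial} if $f=b^q-b$ for some $b\in K$.

\begin{lemma}\label{weil}
If $f$ is nontrivial of degree at most $q^L$, then $\delta_m\ge1/4$ for all $m\ge2L+6$ prime to $p$.
\end{lemma}
\begin{proof}
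The equation $y^q-y=f$ defines a nonzero Galois character with values in $\F_q$, which sends $\Frob_a$ to $T_m(a)$ away from the poles. Compose it with an additive character $\psi$ so that it stays nontrivial. If the result comes from the constant field, then $T_m(a)\ne0$ away from the poles, because $p\nmid m$. Otherwise Weil's bound \cite{We} gives $|\sum_a\psi(T_m(a))|\le4q^{L+m/2}\le q^m/2$, while the real part of the sum is at least $(1-2\delta_m)q^m$.
\end{proof}

Taking a product of two parameter spaces, we place Theorems \ref{trig} and \ref{symp} in one setting. We have two abelian schemes $\mathcal A_1,\mathcal A_2$ over a fixed variety $S$, and $A_1,A_2$ are their fibres at one point $c\in S(K)$ of degree $O(h)$. In Theorem \ref{trig} there are finitely many choices of $S$, according to the degrees in $x$. Implied constants may depend on $q$, $\ell$, $S$ and the $\mathcal A_i$.

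By noetherian induction, $S$ is a finite union of locally closed pieces with the properties below. We replace $S$ by the piece containing $c$.
\begin{enumerate}
\item[(a)] $S=\operatorname{Spec}\F_q[x_1,\dots,x_d,y,1/\Delta]/(P)$ is integral, and $\partial P/\partial y$ divides $\Delta$.
\item[(b)] Each $\mathcal A_i$ is projective, has constant $p$-rank, and has free $H^1_{\rm dR}$.
\item[(c)] The $\ell$-torsion of both $\mathcal A_i$ is trivialized by a Galois \'etale cover of $S$ defined by one monic polynomial.
\end{enumerate}
A fixed regular function on $S$ has degree $O(h)$ at $c$. Hence $c$ extends to a map $U\to S$, where $U\subset\mathbb A^1$ omits $O(h)$ geometric points.

If the two $p$-ranks differ, then $U(\F_{q^m})\subset\cN_m$ for all $m$ and there is nothing to prove. So we assume that both equal $\rho\ge1$. Let $\eta_i:\pi_1(U)\to\Z_p^*$ be the determinant of the Tate module of the \'etale quotient of $A_i[p^\infty]$. For $a\in U(\F_{q^m})$, the number $\eta_i(\Frob_a)$ is the product of those Frobenius eigenvalues of the fibre which are $p$-adic units. Put
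\[
N=2(q-1),\qquad \xi=(\eta_1/\eta_2)^N .
\]
If the fibres at $a$ are isogenous over $\overline\F_q$, then $(\eta_1/\eta_2)(\Frob_a)$ is a root of unity in $\Z_p$, so its order divides $N$. Therefore
\begin{equation}\label{detect}
\xi(\Frob_a)\ne1\quad\Longrightarrow\quad a\in\cN_m .
\end{equation}

We use the following known results.

\begin{lemma}\cite[Section 6.4]{FJ}\label{cheb}
Let $K'/K$ be a Galois extension of degree $O(1)$ and genus $O(h)$, unramified over $U$. Every conjugacy class of its Galois group is the class of $\Frob_a$ for some $a\in U(\F_{q^m})$ with $m\le2\log_qh+O(1)$.
\end{lemma}

\begin{lemma}[Zarhin, Mori; see {\cite[Chapter XII]{MB}}]\label{tate}
Over a global function field, the representation $V(A)$ is semisimple and determines $A$ up to isogeny.
\end{lemma}

\begin{lemma}[\'Etesse \cite{Et}; see also \cite{La}]\label{over}
The convergent $F$-isocrystal given by the first crystalline cohomology of a projective abelian scheme over a smooth variety over $\F_q$ is overconvergent.
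\end{lemma}

\section{The geometric point of view}\label{geometry}

Here we deduce Theorems \ref{trig} and \ref{symp} from two statements. The first is proved in Section \ref{traces} and the second in Section \ref{unit}.

\begin{theorem}\label{additive}
Let $L$ and $s$ be positive integers with $10\sqrt L\log L\le s\le L/4$. Let $f\in K$ be nontrivial, of degree at most $q^L$. Then for some $m$ with $L+2s\le m\le L+3s$,
\[
\delta_m(f)\ge\exp\left(-40\,\frac Ls\,\log^2\frac Ls\right)\ge2^{-s}.
\]
\end{theorem}

\begin{proposition}\label{layer}
Suppose that $\xi\not\equiv1\pmod{p^{k_0}}$. Then there are $1\le k<k_0$ and a nontrivial $f\in K$ of degree $O(k_0^{O(1)}h)$ such that
\[
\xi(\Frob_a)\equiv1+p^k\,T_m(a)\pmod{p^{k+1}}
\]
for every $m$ and every $a\in U(\F_{q^m})$ which is not a pole of $f$.
\end{proposition}

To apply the proposition we need a bound for $k_0$, and this is where the monodromy enters. Write $V_i=V(A_i)$, and let $G\subset\GL(V_1)\times\GL(V_2)$ be the monodromy group of $A_1\times A_2$. Let $H\subset\GL(V_1)$ be $\Sp_{2g}$ in the symplectic case. In the trigonal case let $H$ be $\SL_g$, acting on $W_1$ and dually on $W_1'$.

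In the trigonal case both $A_i$ are ordinary over $U$, and we note the following.
\begin{quote}
$(*)$ For $a\in U(\F_{q^m})$ and every prime of $\overline\Q$ above $p$, the eigenvalues of $\Frob_a$ on each of $W_i,W_i'$ include a unit, and also a number with the same valuation as $q^m$.
\end{quote}
Indeed, the eigenvalues can be computed in crystalline cohomology. The unit root part of the latter reduces modulo $p$ to $H^1(\cO)$ of the fibre. The two eigenspaces of $H^1(\cO)$ have dimensions $(2d_1+d_2-3)/3$ and $(d_1+2d_2-3)/3$, where $d_1,d_2\ge0$ and $d_1+d_2=g+2$ (see \cite[Section 2]{BDFL}). Both are positive. This gives the units, and the duality between $W_i$ and $W_i'$ gives the rest.

\begin{lemma}\label{product}
If $A_1$ and $A_2$ are not isogenous over $\overline K$, then $G\supset H\times1$.
\end{lemma}
\begin{proof}
By Lemma \ref{tate} the Lie algebra of $G$ is reductive. So it has a simple ideal $\mathfrak h$ which projects isomorphically onto the Lie algebra of $H$. If $\mathfrak h$ acts trivially on $V_2$ we are done. Suppose that it does not. We show that $V_1\cong V_2$ as representations of $G^\circ$, which by Lemma \ref{tate} gives an isogeny over a finite extension of $K$.

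\textbf{Case 1:} $H=\Sp_{2g}$. The only nontrivial $\mathfrak h$-module of dimension $2g$ is the standard one, so $V_1\cong V_2$ as $\mathfrak h$-modules. The complementary ideal acts on each by scalars. These scalars agree because $\det V_1=\det V_2$.

\textbf{Case 2:} $H=\SL_g$. A nontrivial $\mathfrak h$-module of dimension $g$ is the standard one or its dual. After exchanging $W_2$ and $W_2'$ if necessary, we get $W_2\cong W_1\otimes\theta$ for a character $\theta$ of $G^\circ$. Let $\Frob_a\in G^\circ$. Then $\theta(\Frob_a)$ is a quotient of two Frobenius eigenvalues. It is an algebraic number of bounded degree, with absolute value $1$ at every place not above $p$. At a place above $p$, all eigenvalues have valuation between those of $1$ and $q^m$, and by $(*)$ both extremes occur in $W_1$. So $\theta(\Frob_a)$ is a unit there too. It is thus a root of unity of bounded order. Such Frobenius elements are Zariski dense in $G^\circ$, so $\theta=1$. Hence $W_1\cong W_2$, and $W_1'\cong W_2'$ by duality.
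\end{proof}

\begin{lemma}\label{depth}
If $G\supset H\times1$, then $\xi\not\equiv1\pmod{p^{k_0}}$ for some $k_0=O(\log h)$.
\end{lemma}
\begin{proof}
We have $G\subset G_1\times\GL(V_2)$, where $G_1$ is $\GSp_{2g}$ or, in the trigonal case, its subgroup preserving $W_1$ and $W_1'$. Let $w_1,\dots,w_{2g}$ and $z_1,\dots,z_{2g}$ be the weights of a maximal torus on $V_1$ and $V_2$. Number them so that $w_j$ is paired with $w_{j+g}$ and, in the trigonal case, $w_1,\dots,w_g$ belong to $W_1$.

Call a $\rho$-element set $I\subset\{1,\dots,2g\}$ \emph{admissible} if it contains no pair $\{j,j+g\}$ and, in the trigonal case, is neither $\{1,\dots,g\}$ nor its complement. For such $I$ the character $w_I=\prod_{j\in I}w_j$ is nontrivial on the torus of $H$. Consider
\[
\varphi=\prod_{I\text{ admissible}}\ \prod_{|J|=\rho}\bigl(w_I^N-z_J^N\bigr).
\]
This is invariant under the Weyl group, so it extends to a regular class function on $G_1\times\GL(V_2)$. It is not identically zero on $H\times1$, and hence not on the image $\Gamma\subset\GL_{4g}(\Z_\ell)$ of $\pi_1(U)$.

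We now follow Faltings \cite{Fa}. After multiplication by a power of the determinant, $\varphi(\gamma)$ is a linear function of $\tau(\gamma)=\bigoplus_{j\le e}\gamma^{\otimes j}$, with $e=O(1)$. Let $M$ be the $\Z_\ell$-span of $\tau(\Gamma)$, a ring of bounded rank. Let $K_1$ be the function field of a component of the pullback to $U$ of the cover in (c). It is the field of a plane curve of bidegree $(O(1),O(h))$, so it has genus $O(h)$. Let $K'$ be its compositum with the field cut out by $\pi_1(U)\to(M/\ell M)^*$. Then $K'/K_1$ is a Galois extension of bounded $\ell$-power degree. It is therefore tame, and it is unramified over $U$. So $K'$ has genus $O(h)$.

By Lemma \ref{cheb} and Nakayama's lemma, the conjugates of the $\tau(\Frob_a)$ with $m\le2\log_qh+O(1)$ span $M$. Hence $\varphi(\Frob_a)\ne0$ for one such $a$. The unit roots of $A_1$ at $a$ form an admissible set, using $(*)$ in the trigonal case. Thus
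\[
\eta_1(\Frob_a)^N-\eta_2(\Frob_a)^N\ne0 .
\]
This is an algebraic integer of bounded degree whose conjugates have size $q^{O(m)}$. Taking its norm shows that its $p$-adic valuation is $O(m)=O(\log h)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{trig} and \ref{symp}]
Since $h$ is only an upper bound, we may assume that it is large. By Lemmas \ref{product} and \ref{depth}, Proposition \ref{layer} provides a nontrivial $f$ of degree at most $h(\log h)^{O(1)}$. Let $L$ be the least integer such that $q^L$ is at least as large as $h$, $\deg f$ and the number of points omitted by $U$. Then $L=\log_qh+O(\log\log h)$.

Let $s$ and $m$ be as in Theorem \ref{additive}. The poles of $f$ and the points outside $U$ make up a proportion at most $2q^{-2s}\le\delta_m/2$ of $\F_{q^m}$. Every other $a$ with $T_m(a)\ne0$ lies in $\cN_m$, by \eqref{detect}. Hence
\[
|\cN_m|\ge\frac{q^m}2\exp\left(-40\,\frac Ls\,\log^2\frac Ls\right).
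\]
For (i) take $s=\lceil10\sqrt L\log L\rceil$. For (ii), with $\varepsilon\le1$, take $s=\lfloor\varepsilon L/4\rfloor$.
\end{proof}

\section{Distribution of the trace for rational functions}\label{traces}

We prove Theorem \ref{additive} by writing $\delta_m$ as the rank of an operator, and placing the operators for different $m$ on one vector space. Throughout, $\deg f\le D=q^L$. For an endomorphism of a finite-dimensional space, $\rk$ denotes its rank divided by the dimension. This is subadditive, and it is unchanged by tensoring with an identity map.

Let $Z$ be a cyclically ordered set of $m$ elements, called \emph{sites}, and let $j^+$ be the successor of $j$. Put
\[
R_Z=\F_q[x_j:j\in Z]\big/\bigl(x_j^q-x_{j^+}:j\in Z\bigr).
\]
If $z$ is any one of the variables, then $R_Z=\F_q[z]/(z^{q^m}-z)$. This is the ring of functions $\F_{q^m}\to\F_{q^m}$ which commute with the $q$-th power map. Multiplication by such a function has rank equal to the number of points where it is nonzero. With our convention at poles, each $f(x_j)$ is an element of $R_Z$, and
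\begin{equation}\label{rank}
\rk\Bigl(\sum_{j\in Z}f(x_j)\Bigr)=\delta_m .
\end{equation}
Writing exponents in base $q$, we see that the basis $1,z,\dots,z^{q^m-1}$ consists of the monomials $\prod x_j^{e_j}$ with $0\le e_j<q$. It does not depend on the choice of $z$. We use it to identify the vector space $R_Z$ with $\bigotimes_{j\in Z}\F_q^{\,q}$.

The first lemma says that $f(x_j)$ barely notices sites which are inserted far ahead of $j$.

\begin{lemma}\label{local}
Let $Z'$ be obtained from $Z$ by inserting a block of consecutive sites. Let $j\in Z$, and let $d$ be the number of sites from $j$ (included) forward to the block (excluded). On $R_{Z'}$, let $F'$ be multiplication by $f(x_j)$. Let $F$ be multiplication by $f(x_j)$ on $R_Z$, tensored with the identity on the block. Then
\[
\rk(F-F')\le3Dq^{-d}.
\]
\end{lemma}
\begin{proof}
We may assume $D<q^d$. Let $m=|Z|$ and $Q=q^m$, let $b$ be the length of the block, and let $z$ be the variable at the first site after the block. The common vector space is
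\[
\mathcal H=\bigoplus_{0\le i<q^b}z^{iQ}\,\F_q[z]_{<Q}.
\]
The ring $R_{Z'}$ acts on $\mathcal H$ modulo $z^{q^bQ}-z$, and $R_Z$ acts on each summand modulo $z^Q-z$. In both rings $x_j=z^{q^{m-d}}$.

Write $f=P_1/P_2$ in lowest terms. The polynomials $u_i=P_i(z^{q^{m-d}})$ have degree at most $D'=DQq^{-d}$. Let
\[
\mathcal H_0=\bigoplus_{0\le i<q^b}z^{iQ}\,\F_q[z]_{<Q-D'} .
\]
For $w\in\mathcal H_0$, both actions of $u_i$ give the ordinary product $u_iw$, since no reduction takes place. In either ring, $f(x_j)u_2-u_1$ is nonzero only where $x_j$ is a pole of $f$. So it acts with $\rk\le D/Q$. It follows that $(F-F')u_2\mathcal H_0$ has dimension at most $(2D/Q)\dim\mathcal H$. Finally, $u_2\mathcal H_0$ has codimension $Dq^{-d}\dim\mathcal H$, and $Q\ge q^d$.
\end{proof}

\begin{proposition}\label{cube}
Let $m_0\ge r\ge2$, let $b_1,\dots,b_r\ge1$, and put $m=m_0+b_1+\dots+b_r$ and $b_J=\sum_{i\in J}b_i$. Then
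\[
\delta_m\le\sum_{\emptyset\ne J\subset\{1,\dots,r\}}\delta_{m-b_J}+3\cdot2^{r-1}m\,D\,q^{-(m_0-\lceil m_0/r\rceil)} .
\]
\end{proposition}
\begin{proof}
Divide a cycle of $m_0$ sites into $r$ nonempty arcs, each of length at most $\lceil m_0/r\rceil$. Insert a block $B_i$ of $b_i$ sites just before the $i$-th arc, and call the resulting cycle $Z$. For $J\subset\{1,\dots,r\}$ let $Z_J$ be $Z$ with the blocks $B_i$, $i\in J$, removed. For $j\in Z_J$ let $F_{j,J}$ be multiplication by $f(x_j)$ on $R_{Z_J}$, tensored with the identity on the removed sites. All these operators act on $\bigotimes_{j\in Z}\F_q^{\,q}$. Consider
\[
\Sigma=\sum_J(-1)^{|J|}\sum_{j\in Z_J}F_{j,J}.
\]

For a site $j$ of the $i$-th arc put $\iota(j)=i$. For $j\in B_i$ put $\iota(j)=i-1$, taken modulo $r$. In both cases $j\notin B_{\iota(j)}$, and going forward from $j$ to $B_{\iota(j)}$ one crosses $r-1$ complete arcs. So if $j\in Z_J$ and $\iota(j)\notin J$, Lemma \ref{local} gives
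\[
\rk\bigl(F_{j,J}-F_{j,J\cup\{\iota(j)\}}\bigr)\le3Dq^{-(m_0-\lceil m_0/r\rceil)} .
\]
Up to signs, $\Sigma$ is a sum of at most $2^{r-1}m$ such differences. By \eqref{rank}, the inner sum in $\Sigma$ has $\rk$ equal to $\delta_{m-b_J}$. The result follows by isolating the term $J=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{additive}]
Put $x=L/s\ge4$. The hypothesis gives
\begin{equation}\label{size}
x\log^2x\le s/100 ,
\end{equation}
and in particular $s\ge700$. Let $m_0=L+2s$ and $r=\lceil m_0/s\rceil$. Then $2\le r\le2x\le s/50$ and $m_0-\lceil m_0/r\rceil\ge L+s$. Choose $m_1\in\{2L+6,2L+7\}$ prime to $p$. For $m\le m_1$ the last term in Proposition \ref{cube} is at most
\[
\epsilon=3\cdot2^{r-1}m_1q^{-s}\le3s^2\,2^{-0.98s}\le\exp(-0.4s).
\]
Let $\delta^*$ be the largest $\delta_m$ with $m_0\le m\le m_0+s$. Put $\alpha=4r\log(3r)$ and $\psi(e)=(1+e/s)^\alpha$. We claim that
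\begin{equation}\label{growth}
\delta_{m_0+e}\le2(\delta^*+\epsilon)\,\psi(e)\qquad(0\le e\le m_1-m_0).
\end{equation}
This is clear for $e\le s$. For $e>s$ write $e=b_1+\dots+b_r$ with all $b_i\ge\lfloor e/r\rfloor\ge(e+s)/(4r)$. Then
\[
\sum_{J\ne\emptyset}\frac{\psi(e-b_J)}{\psi(e)}\le\sum_{J\ne\emptyset}\exp\left(-\frac{\alpha|J|}{4r}\right)=\left(1+\frac1{3r}\right)^r-1<\frac12 .
\]
So \eqref{growth} follows by induction from Proposition \ref{cube}.

Take $e=m_1-m_0$. We have $1+e/s\le4x$, so $\psi(e)\le\exp(8x\log(6x)\log(4x))\le\exp(37x\log^2x)$. Since $\delta_{m_1}\ge1/4$ by Lemma \ref{weil}, we obtain
\[
\delta^*+\epsilon\ge\tfrac18\exp(-37x\log^2x)\ge2\exp(-40x\log^2x).
\]
By \eqref{size}, $\exp(-40x\log^2x)\ge\exp(-0.4s)$, which is at least $\epsilon$ and at least $2^{-s}$. The theorem follows.
\end{proof}

\section{Unit roots}\label{unit}

We now prove Proposition \ref{layer}. Let $\Z_q$ be the ring of Witt vectors of $\F_q$, and let $\cR$ be the $p$-adic completion of $\Z_q[t]_{(p)}$. It is a discrete valuation ring with residue field $K$. Let $\cR_U\subset\cR$ be the $p$-adically complete lift of the coordinate ring of $U$. The $\Z_q$-linear map $\sigma:t\mapsto t^q$ acts on both rings, and $1,t,\dots,t^{q-1}$ is a basis of $\cR$ over $\sigma(\cR)$.

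An element of $\cR$ has \emph{degree at most $D$ modulo $p^k$} if it is congruent to a quotient of polynomials of degree at most $D$, with denominator not divisible by $p$. We write $[a]$ for the Teichm\"uller lift of $a$.

The first lemma is a consequence of overconvergence. We use the standard description of $F$-crystals by connections and Frobenius matrices \cite{BBM,Ka}.

\begin{lemma}\label{matrix}
For $i=1,2$ there are a $2g\times2g$ matrix $\Phi_i$, a vector $e_i\not\equiv0\pmod p$ and a unit $\mu_i$, all over $\cR_U$, such that
\[
\Bigl(\bigwedge\nolimits^{\rho}\Phi_i\Bigr)e_i^\sigma=\mu_ie_i,\qquad
\eta_i(\Frob_a)=\prod_{j=0}^{m-1}\mu_i\bigl([a]^{q^j}\bigr)\quad\text{for }a\in U(\F_{q^m}).
\]
For every $k$, the entries of $\Phi_i$ have degree $O(k^{O(1)}h)$ modulo $p^k$.
\end{lemma}
\begin{proof}
We drop the index $i$. Lift the presentation (a) to a smooth $\Z_q$-algebra $\cO$, with completion $\widehat\cO$ and weak completion $\cO^\dagger$. A fixed element of $\cO^\dagger$ is congruent modulo $p^k$ to a polynomial of degree $O(k)$ in the generators $x_1,\dots,x_d,y,1/\Delta$. Fix a $\Z_q$-linear lift $\phi$ of the $q$-th power map to $\cO^\dagger$.

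The Dieudonn\'e crystal of $\mathcal A$ gives an $\widehat\cO$-module $\mathbb D$, free by (b), with a connection and a $q$-Frobenius. By Lemma \ref{over}, $\mathbb D[1/p]$ and these structures come from a finite projective $\cO^\dagger[1/p]$-module $M^\dagger$. As $M^\dagger$ is dense, it contains a basis of $\mathbb D$. This is also a basis of $M^\dagger$, because $\widehat\cO$ is faithfully flat over $\cO^\dagger$. In this basis the connection matrices and the Frobenius matrix $\Phi_S$ have entries in $\widehat\cO\cap\cO^\dagger[1/p]=\cO^\dagger$.

Let $T_\nu$ be the matrix obtained by applying $\prod_j\nabla(\partial/\partial x_j)^{\nu_j}$ to the basis. The connection is nilpotent modulo $p$, so $T_\nu\equiv0\pmod{p^k}$ unless $|\nu|=O(k)$. By induction on $|\nu|$, the entries of $T_\nu$ are congruent modulo $p^k$ to polynomials of degree $O(k|\nu|)$ in the generators. None of this depends on $c$.

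Next we lift $c$ to a homomorphism $\tilde c:\widehat\cO\to\cR_U$. Lift the $c(x_j)$ and $c(y)$ to rational functions of the same degrees, and correct the last one by Newton's iteration for $P=0$. Precision $p^k$ needs $\lceil\log_2k\rceil$ steps, and each step multiplies degrees by a bounded factor. So the images of the generators have degree $O(k^{O(1)}h)$ modulo $p^k$.

Write $\sigma\tilde c(x_j)-\tilde c\phi(x_j)=p\beta_j$. Working modulo $p^{k+1}$, we see that $\beta_j$ satisfies a bound of the same form. The Frobenius matrix of the pulled back crystal, with respect to $\sigma$, is
\[
\Phi=\tilde c(\Phi_S)\sum_\nu\frac{p^{|\nu|}}{\nu!}\,\beta^\nu\;\tilde c\phi(T_\nu).
\]
The coefficients $p^{|\nu|}/\nu!$ lie in $\Z_p$. Modulo $p^k$, the entries of $\Phi$ are thus polynomials of degree $O(k^3)$ in the $\beta_j$ and the images of the generators. This gives the degree bound.

Since the $p$-rank is constant on $U$, the \'etale quotient of $A[p^\infty]$ defines a Frobenius-stable direct summand of rank $\rho$. Its top exterior power is free, as $U$ is open in $\mathbb A^1$. Let $e$ be a generator and $\mu$ its eigenvalue. Specializing at $[a]$ gives the formula for $\eta(\Frob_a)$.
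\end{proof}

The vectors $e_i$ and the units $\mu_i$ may have degree exponential in $k$ modulo $p^k$. The next lemma avoids them. The essential point is that its bound does not depend on $k$.

\begin{lemma}\label{lattice}
Let $k\ge1$, and let $\Psi_1,\Psi_2$ be $d\times d$ matrices over $\Z_q[t]$ with entries of degree at most $D$. Suppose that
\[
\Psi_iy_i^\sigma\equiv\lambda_iy_i\pmod{p^{k+1}},\qquad\lambda_1-\lambda_2=p^kf_0,
\]
where $y_i\in\cR^d$ is nonzero modulo $p$, $\lambda_i\in1+p\cR$ and $f_0\in\cR$. Then $f_0\equiv f+b^q-b\pmod p$ for some $f,b\in K$ with $\deg f=O_{q,d}(D)$.
\end{lemma}
\begin{proof}
Put $\Psi=\Psi_1\oplus\Psi_2$, and form the column vectors $y=(y_1,y_2)$ and $y'=(y_1,0)$. Let $\mathcal L$ be the set of row vectors $l\in\Z_q[t]^{2d}$ with $ly\equiv0\pmod{p^k}$.

\textbf{Step 1:} some $l\in\mathcal L$ of degree at most $D$ has $ly'\not\equiv0\pmod p$.

Without the condition on the degree, such an $l$ exists. Indeed, each $y_i$ has a unit coordinate, and it suffices to write a linear relation between these two coordinates modulo $p^k$ and clear denominators. For any $l\in\mathcal L$ write
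\begin{equation}\label{cartier}
l\Psi=\sum_{j=0}^{q-1}t^j\,l_j^\sigma,\qquad l_j\in\Z_q[t]^{2d},\quad\deg l_j\le\frac{\deg l+D}q .
\end{equation}
Multiplying by $y^\sigma$ gives $\sum_jt^j(l_jy)^\sigma\equiv\lambda_1\,ly\equiv0\pmod{p^k}$. So every $l_j$ lies in $\mathcal L$. Multiplying by $y'^\sigma$ shows that if $ly'\not\equiv0\pmod p$, then the same holds for some $l_j$. If $\deg l>D$ then $\deg l_j<\deg l$, so repeating the process proves the claim.

\textbf{Step 2:} reduction to a matrix over $K$.

Let $\mathcal L_D$ be the set of $l\in\mathcal L$ of degree at most $D$. It is stable under $l\mapsto l_j$. It contains $p^k$ times each standard basis vector, so its $\cR$-span has rank $2d$. Since $\cR$ is a discrete valuation ring, we can choose a basis of this span inside $\mathcal L_D$. Let $B$ be the matrix with these rows. By \eqref{cartier}, the matrix
\[
\Omega=B\Psi(B^\sigma)^{-1}
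\]
has entries in $\cR$. They are quotients of polynomials of degree $O(D)$. After cancelling powers of $p$, we see that the reduction $\overline\Omega$ modulo $p$ has degree $O(D)$.

The vectors $w=By'$ and $u=p^{-k}By$ have entries in $\cR$, and $w\not\equiv0\pmod p$ by Step 1. Modulo $p^{k+1}$ we have $\Psi y'^\sigma\equiv\lambda_1y'$ and $\Psi y^\sigma\equiv\lambda_2y+p^kf_0y'$. Multiplying by $B$ and by $p^{-k}B$, and reducing modulo $p$, gives
\begin{equation}\label{unipotent}
\overline\Omega\,\overline w^\sigma=\overline w,\qquad\overline\Omega\,\overline u^\sigma=\overline u+\overline f_0\,\overline w .
\end{equation}

\textbf{Step 3:} extraction of $f$.

The column spaces of $\overline\Omega\,\overline\Omega^\sigma\cdots\overline\Omega^{\sigma^{j-1}}$ decrease with $j$, and are constant for $j\ge2d$. Let $Y$ be the final one. It has a basis of degree $O(D)$, and by \eqref{unipotent} it contains $\overline w$ and $\overline u$. In this basis the map $x\mapsto\overline\Omega x^\sigma$ on $Y$ has an invertible matrix of degree $O(D)$.

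If $\Theta$ is invertible and $\Theta x^\sigma=x$, then \eqref{degrules} gives
\begin{equation}\label{fixed}
(q-1)\deg x\le\deg\Theta^{-1}.
\end{equation}
So $\overline w$ has degree $O(D)$. Exchange a basis vector for $\overline w$ and list it first. The matrix becomes
\[
\begin{pmatrix}1&\gamma\\0&\Theta\end{pmatrix},
\]
still of degree $O(D)$, with $\Theta$ invertible. Let $(b,x)$ be the coordinates of $\overline u$. The second equation in \eqref{unipotent} says that
\[
b^q+\gamma x^\sigma=b+\overline f_0,\qquad\Theta x^\sigma=x .
\]
By \eqref{fixed}, $f=\gamma x^\sigma$ has degree $O(D)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{layer}]
Put $\Lambda=(\mu_1/\mu_2)^N$. Consider the integers $k$ for which
\begin{equation}\label{cobound}
\Lambda\equiv v^\sigma/v\pmod{p^k}\quad\text{for some }v\in\cR^* .
\end{equation}
This holds for $k=1$, with $v=(\mu_1/\mu_2)^2$. If it holds for $k$, then the product of the $\Lambda([a]^{q^j})$ telescopes modulo $p^k$ for all but finitely many $a$. Then $\xi\equiv1\pmod{p^k}$ by the Chebotarev density theorem. So there is a largest such $k$, and $k<k_0$. Fix it, together with $v$.

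By Lemma \ref{matrix} there are $Q\in\Z_q[t]$, not divisible by $p$, and polynomial matrices $\Psi_i$ of degree $O(k_0^{O(1)}h)$ with
\[
\Psi_i\equiv\Bigl(Q\bigwedge\nolimits^\rho\Phi_i\Bigr)^{\otimes N}\pmod{p^{k+1}}.
\]
The vector $e_i^{\otimes N}$ has eigenvalue $(Q\mu_i)^N$. Dividing an eigenvector by a unit $z$ multiplies its eigenvalue by $z/z^\sigma$. Let $y_2=e_2^{\otimes N}/(Q\mu_2)^2$ and $y_1=e_1^{\otimes N}/((Q\mu_2)^2v)$. Their eigenvalues satisfy $\lambda_2\equiv1\pmod p$ and $\lambda_1/\lambda_2=\Lambda v/v^\sigma$. So Lemma \ref{lattice} applies. It gives $f$ of the required degree, and $b$, with
\[
\Lambda\equiv\frac{v^\sigma}v\bigl(1+p^k(f+b^q-b)\bigr)\equiv\frac{v_1^\sigma}{v_1}\bigl(1+p^kf\bigr)\pmod{p^{k+1}},
\]
where $v_1=v(1+p^kb)$ and we use arbitrary lifts of $f$ and $b$.

If $f$ were trivial it could be absorbed into $v_1$ in the same way, against the maximality of $k$. Taking the product over the points $[a]^{q^j}$ gives the stated congruence for all but finitely many $a$. Its two sides are the values at $\Frob_a$ of two Galois characters, namely $\xi$ modulo $p^{k+1}$ and the character of $y^q-y=f$. So these characters are equal. Both are unramified at every point of $U$ where $f$ is regular, and the congruence holds at all such points.
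\end{proof}

This completes the proof of Theorems \ref{trig} and \ref{symp}.

\section{Elliptic curves}\label{elliptic}

\begin{proof}[Proof of Theorem \ref{ell}]
If $j(E_i)$ is a $p$-th power, then $E_i$ is the Frobenius twist of a curve over $K$, to which it is isogenous. Isogenies preserve conductors, traces and semistability. So we may assume that $j(E_i)\notin K^p$. By the theorem of Pesenti and Szpiro \cite{PS}, the minimal discriminant of $E_i$ then has degree at most $6(n-2)$. Hence $E_i$ has a Weierstrass equation with coefficients of degree $O(n)$.

A non-isotrivial elliptic curve is ordinary, and its monodromy group contains $\SL_2$ by Igusa's theorem \cite{Ig}. If $a_v(E_1)=\pm a_v(E_2)$, then the fibres at $v$ are isogenous over $\overline\F_q$. Apply Theorem \ref{symp} to the family of all Weierstrass equations. For $C$ large enough, it shows that $E_1$ and $E_2$ are isogenous over $\overline K$. The group $\operatorname{Hom}_{\overline K}(E_1,E_2)$ is infinite cyclic, so Galois acts on it by a character $\chi$ with values $\pm1$. Thus $E_2$ is isogenous over $K$ to the twist of $E_1$ by $\chi$.

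Now suppose that all the signs are $+$ and that $\chi\ne1$. At the places of $U$ we have $a_v(E_2)=\chi(v)a_v(E_1)$, and $a_v(E_1)\ne0$ because the fibre is ordinary. For a contradiction it is enough to find $a\in U(\F_{q^m})$ with $\chi(\Frob_a)=-1$ and $m$ in the range of the theorem.

\textbf{Case 1:} both curves are semistable. Inertia acts unipotently on both Tate modules, so $\chi$ is unramified everywhere. It is therefore the character of $\F_{q^2}/\F_q$. Any $a$ with $m$ odd will do, and one exists with $m\le\log_qn+O(1)$.

\textbf{Case 2:} $p=2$. The character $\chi$ occurs in $V(E_1)^\vee\otimes V(E_2)$, so its Swan conductor has degree $O(n)$. It is thus given by an equation $y^2+y=f_1$ with $\deg f_1=O(n)$. For $f=f_1+f_1^2+f_1^4+\dots+f_1^{q/2}$ we have $T_m(a)=\Tr_{\F_{q^m}/\F_2}f_1(a)$. So $f$ is nontrivial, and Theorem \ref{additive} gives the required $a$, as at the end of Section \ref{geometry}.
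\end{proof}

\section{Examples}\label{examples}

Fix a non-isotrivial semistable elliptic curve $E/K$, for instance the universal curve over $X_1(5)$, or over $X_1(7)$ if $p=5$. Let $n_0\ge1$ be its number of bad fibres over $\mathbb A^1(\overline\F_q)$. For a nonconstant polynomial $u$, the pullback $u^*E$ is semistable, and its conductor and coefficients have degree $O(\deg u)$. It has at most $n_0\deg u$ bad fibres over $\mathbb A^1(\overline\F_q)$, with equality if $u'=1$. For semistable curves this number is invariant under isogeny over $\overline K$.

\begin{proposition}\label{sharp}
For every $M$ there are semistable non-isotrivial elliptic curves over $K$, with conductors and coefficients of degree $O(q^M)$, which are not isogenous over $\overline K$ but have the same traces at all places of good reduction of degree at most $M$.
\end{proposition}
\begin{proof}
Let $\Pi$ be the product of the monic irreducible polynomials of degree at most $M$, so that $\deg\Pi\le2q^M$. The polynomial $u=t+\Pi^p$ fixes every point of $\mathbb P^1$ of degree at most $M$. It has $u'=1$ and $\deg u>1$. Take $E$ and $u^*E$.
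\end{proof}

The same substitution shows that Theorems \ref{trig} and \ref{symp} are sharp whenever $A_1$ has a finite place where the reduction is not potentially good.

\begin{proposition}\label{single}
For every $j\ge2$ there are semistable non-isotrivial elliptic curves over $K$, with coefficients of degree $O(q^j)$, which are not isogenous over $\overline K$ and have $\cN_{2j}=\emptyset$.
\end{proposition}
\begin{proof}
Put $R=q^j$, $u_1=t^R+t^2$ and $u_2=t^{2R}+t$. The curve $u_1^*E$ has at most $Rn_0$ bad fibres over $\mathbb A^1(\overline\F_q)$, and $u_2^*E$ has $2Rn_0$. For $a\in\F_{R^2}$ we have $u_2(a)=u_1(a)^R$. So at a point of good reduction the two fibres are related by a Frobenius isogeny.
\end{proof}

\section{Heuristic}\label{heuristic}

We close with a model for Proposition \ref{cube}. It is not used in the proofs.

Think of a point of $\F_{q^m}$ as a cyclic word of length $m$ in $q$ letters, and of Frobenius as the rotation of the word. A function of degree $q^L$ should then depend on $L$ consecutive letters. Its trace is its sum over the $m$ windows of length $L$. A trivial function has zero sum on every cyclic word, and the converse is the simplest case of Liv\v sic's theorem on periodic orbits \cite{Li}. The question is how long the words must be.

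Suppose that $m\ge(1+\varepsilon)L$. Mark $r$ equally spaced positions on the word, with $r$ somewhat larger than $1/\varepsilon$. Every window then misses one of the marks. At each mark we may insert a letter or not, which gives $2^r$ words. In the alternating sum of their traces each window cancels, because it cannot see one of the insertions. So if the trace vanishes in $r$ consecutive lengths, it vanishes in the next one, and then in all greater lengths.

There is no map between $\F_{q^{m+1}}$ and $\F_{q^m}$ that deletes a letter. Lemma \ref{local} provides a substitute, in which the letters are the base $q$ digits of exponents and equality holds up to small rank. The operators $F_{j,J}$ for different $J$ need not commute, so the argument handles sums and not products. This is why we pass from the Frobenius polynomials to one $p$-adic digit of the product of their unit roots, where multiplication becomes addition.

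\end{document}
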